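\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\J}{\mathcal J}
\newcommand{\E}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\diff}{\,\mathrm d}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}
\title[Critical Neumann problems and the Lin--Ni conjecture]{Infinitely many positive solutions of critical Neumann problems and application to the Lin--Ni conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

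\begin{abstract}
We prove that the Neumann problem for $-\Delta u+\mu u=u^{\frac{N+2}{N-2}}$ has infinitely many positive solutions for every $\mu>0$ in every smooth bounded convex domain of dimension $N\ge4$. Thus the Lin--Ni conjecture fails in each of these domains. The result extends to many nonconvex domains, to fractional powers of the operator and to a class of variable exponents.
\end{abstract}

\maketitle

\section{Introduction}

Elliptic equations with critical growth appear in conformal geometry, in models of chemotaxis and pattern formation, and in the study of sharp Sobolev imbeddings. Their lack of compactness is described by the concentration-compactness principle of Lions \cite{Lions}, which has been extended to variable exponents \cite{BS}, to fractional orders \cite{PP}, and to both at once by Ho and Kim \cite{HK}. Combining their principle with genus theory, Ho and Kim obtained $k$ pairs of solutions of a critical nonlocal problem when the coefficient of the critical term is below a threshold depending on $k$.

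Such results raise the question whether a critical problem with \emph{fixed} coefficients has infinitely many solutions. For the Brezis--Nirenberg problem this was proved by Devillanova and Solimini \cite{DS} when $N\ge7$, and by Sun, Wei and Yang \cite{SWY} in the three-dimensional ball. For positive solutions genus theory gives no information. The basic problem here is the Euler--Lagrange equation of the critical imbedding of $H^1(\Omega)$,
\begin{equation}\label{LN}
-\Delta u+\mu u=u^{\frac{N+2}{N-2}},\quad u>0\ \text{ in }\Omega,\qquad \partial_\nu u=0\ \text{ on }\partial\Omega,
\end{equation}
where $\Omega\subset\R^N$ is a smooth bounded domain and $\mu>0$.

Lin and Ni \cite{LN} conjectured that \eqref{LN} has only the constant solution when $\mu$ is small. This is true for convex domains in $\R^3$, by Zhu \cite{Zhu} and Wei and Xu \cite{WX}. Druet, Robert and Wei \cite{DRW} proved it for $N=3$ and $N\ge7$ when $\partial\Omega$ has positive mean curvature, among solutions obeying a given energy bound. For $N=4,5,6$ nonconstant solutions exist for small $\mu$, in balls \cite{AY,BKP} and in general domains \cite{RW,WXY}. In particular, Rey and Wei \cite{RW} found $k$ solutions for $N=5$ and $\mu<\mu_k$. For fixed $\mu$, Wang, Wei and Yan constructed infinitely many solutions in certain symmetric domains, nonconvex in \cite{WWY1} and convex in \cite{WWY2}. To our knowledge, infinitely many solutions of \eqref{LN} have been obtained only under symmetry assumptions, and for $N\ge7$ the conjecture has remained undecided for a general convex domain.

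The aim of this paper is to settle both questions for all smooth convex domains. We consider the more general problem
\begin{equation}\label{eq}
(\mu-\Delta_\nu)^su=u^{q(x)-1},\quad u>0\ \text{ in }\Omega,
\end{equation}
where $\Delta_\nu$ is the Neumann Laplacian, $0<s\le1$, $N\ge2+2s$ and $2<q(x)\le2_s^*:=\frac{2N}{N-2s}$. We assume that $\Omega$ has chords of locally extremal length and that the critical set $\{q=2_s^*\}$ contains a neighborhood of them. We prove that, for every $\mu>0$ and every large integer $k$, problem \eqref{eq} has a solution made of $k$ bubbles lined up near such a chord (Theorem~\ref{main}). Consequently, \emph{problem \eqref{LN} has infinitely many solutions for every $\mu>0$, every $N\ge4$ and every smooth bounded convex domain} (Corollary~\ref{cor}). By \cite{Zhu,WX}, the restriction on $N$ is sharp.

The finite-dimensional reduction that we use is classical \cite{Rey,DFM}. The idea of taking the number of bubbles as the large parameter is due to Wei and Yan \cite{WY}, and local Pohozaev identities were used to compute reduced equations in \cite{PWY}. Spikes along a segment orthogonal to the boundary were constructed for a singularly perturbed subcritical problem by Ao, Musso and Wei \cite{AMW}. In \cite{WWY1,WWY2,WY} symmetry keeps the number of unknowns bounded, whereas we have $k(N+1)$ unknowns, and the errors decay very slowly when $N$ is large. Two facts overcome this. First, if the gaps between the bubbles are used as variables, the Hessian of the interaction energy is invertible in $\ell^\infty$ uniformly in $k$ (Theorem~\ref{lattice}). Second, the total force on the first $n$ bubbles can be computed with an error independent of $n$ (Theorem~\ref{derivative}).

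We do not treat domains without such chords. We also note that the operator in \eqref{eq} is linear and spectral, so the quasilinear operators of \cite{HK} are not covered.

The paper is arranged as follows. Section~\ref{Pre} collects properties of the Green function and of the standard bubble. In Section~\ref{Lat} we study the energy of a chain of point charges. In Section~\ref{Red} we reduce \eqref{eq} to finite dimensions and compute the derivative of the reduced energy. Section~\ref{App} contains the existence theorem. The Appendix gives the topological lemma used in its proof.

\section{The Neumann Green function and the standard bubble}\label{Pre}

Throughout, $\Omega\subset\R^N$ is a bounded domain with $C^\infty$ boundary, $d_\Omega(x):=\dist(x,\partial\Omega)$, and
\begin{itemize}
\item[$(\mathcal S)$] $\mu>0$, $0<s\le1$ and $m:=N-2s\ge2$.
\end{itemize}
We write $A\asymp B$ if $C^{-1}B\le A\le CB$, and we set
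$$
p:=2_s^*-1=\frac{N+2s}{m},\qquad \omega(r):=\begin{cases}r^{2-m}&\text{if }m>2,\\ \log(1/r)&\text{if }m=2.\end{cases}
$$
Let $P_t^0(x)=(4\pi t)^{-N/2}e^{-|x|^2/4t}$ and let $P_t(x,y)$ be the Neumann heat kernel of $\Omega$. The operator $\G:=(\mu-\Delta_\nu)^{-s}$ and the Bessel potentials on $\R^N$ have the kernels
$$
G(x,y)=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}e^{-\mu t}P_t(x,y)\diff t,\qquad
K_\beta(x)=\frac1{\Gamma(\beta)}\int_0^\infty t^{\beta-1}e^{-\mu t}P^0_t(x)\diff t .
$$
Put $K:=K_s$ and $H(x,y):=G(x,y)-K(x-y)$. Let $\Phi(x)=c_0|x|^{-m}$ be the Riesz kernel, obtained from $K$ by taking $\mu=0$. The formula for $K_\beta$ gives
\begin{equation}\label{K1}
K\le\Phi,\qquad |\nabla K|\le|\nabla\Phi|,\qquad \ell^mK(\ell\,\cdot)\to\Phi\ \text{ in }C^1_{\rm loc}(\R^N\setminus\{0\})\text{ as }\ell\to0 .
\end{equation}
By scaling, $mK+x\cdot\nabla K=2\mu\,\partial_\mu K$. The same formula therefore gives, with a constant $c_1>0$,
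\begin{equation}\label{K2}
mK+x\cdot\nabla K=-2s\mu K_{s+1},\qquad K_{s+1}(x)=(c_1+o(1))\,\omega(|x|)\ \text{ as }x\to0 .
\end{equation}

In the next proposition the bounds for $P_t$ can be found in \cite{GS}. The gradient bounds follow from them by parabolic Schauder estimates at scale $\sqrt t$.

\begin{proposition}\label{heat}
For $0<t\le1$ and $x,y\in\Omega$,
$$
P_t(x,y)\ge C^{-1}t^{-\frac N2}e^{-C|x-y|^2/t},\qquad P_t(x,y)+\sqrt t\,|\nabla_xP_t(x,y)|\le Ct^{-\frac N2}e^{-|x-y|^2/Ct}.
$$
For $t\ge1$ we have $P_t+|\nabla_xP_t|\le C$.
\end{proposition}

\begin{proposition}\label{green}
The following assertions hold.
\begin{itemize}
\item[(i)] $G(x,y)\asymp|x-y|^{-m}$ and $|\nabla_xG(x,y)|\le C|x-y|^{-m-1}$.
\item[(ii)] $|\nabla_x^nH(x,y)|\le C(d_\Omega(x)+|x-y|)^{-m-n}$ for $n=0,1$.
\item[(iii)] For $a\in\partial\Omega$ let $y^a$ be the reflection of $y$ in the tangent hyperplane at $a$. Fix $T>1$. Then, as $\ell\to0$,
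$$
\nabla_x^nH(x,y)=\nabla^n\Phi(x-y^a)+o(\ell^{-m-n}),\qquad n=0,1,
$$
uniformly for $a\in\partial\Omega$ and $x,y\in\Omega\cap B(a,T\ell)$ with $d_\Omega(x),d_\Omega(y)\ge\ell/T$.
\end{itemize}
\end{proposition}

\begin{proof}
Integrating Proposition~\ref{heat} gives (i). Put $d=d_\Omega(x)$. If $|x-y|\ge d/4$, then (ii) follows from (i) and \eqref{K1}. Otherwise $P_t(\cdot,y)-P^0_t(\cdot-y)$ solves the heat equation in $B(x,d/2)$ with zero initial value, and it is $O(d^{-N})$ on the lateral boundary. By the maximum principle and interior estimates, it is $O(d^{-N})$ at $x$ and its gradient is $O(d^{-N-1})$ there. Using these bounds for $t\le d^2$ and Proposition~\ref{heat} for $t\ge d^2$, we get (ii).

For (iii), take any sequence of data with $\ell\to0$. By Proposition~\ref{heat} and Schauder estimates, a subsequence of $\ell^NP_{\ell^2t}(a+\ell X,a+\ell Y)$ converges locally in $C^1$, for $t>0$, to a solution of the Neumann heat equation in a half-space. The limit has mass one and satisfies the Gaussian upper bound, so its initial value is the Dirac mass at $Y$. Hence it equals $P_t^0(X-Y)+P_t^0(X-Y^*)$, where $Y^*$ is the reflected point. The bounds used for (ii) allow us to pass to the limit in the integral over $t$.
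\end{proof}

The kernel $G$ is weakly singular and continuous off the diagonal, so $\G:L^\infty(\Omega)\to C(\overline\Omega)$ is compact. By a \emph{solution} of \eqref{eq} we mean a function $u\in C(\overline\Omega)$, positive on $\overline\Omega$, such that $u=\G(u^{q(\cdot)-1})$. It lies in the domain of $(\mu-\Delta_\nu)^s$ and satisfies \eqref{eq} in $L^2(\Omega)$. In the case \eqref{LN} it is a classical solution.

Let $U$ be the positive multiple of $(1+|x|^2)^{-m/2}$ that satisfies $U=\Phi*U^p$. Splitting the integral according to whether $|x-y|<|x|/2$, we find
\begin{equation}\label{tail}
\Phi*\big(U^p\one_{\{|y|>T\}}\big)\le CT^{-2s}U,\qquad T\ge1 .
\end{equation}
Set $Z^0:=\frac m2U+x\cdot\nabla U$ and $Z^l:=\partial_lU$ for $1\le l\le N$.

\begin{proposition}[\cite{Rey} for $s=1$, \cite{DDS} for $s<1$]\label{nondeg}
The solutions of $\phi=\Phi*(pU^{p-1}\phi)$ with $|\phi|\le CU$ are exactly the linear combinations of $Z^0,\dots,Z^N$.
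\end{proposition}

We fix $\eta^0,\dots,\eta^N\in C_c^\infty(B(0,1))$ such that the matrix $\big(\int\eta^lZ^{l'}\big)$ is the identity.

\section{The lattice energy $I_k$}\label{Lat}

In this section we study $k$ point charges between two parallel mirrors. Let $k\ge3$ and $e:=(0,\dots,0,1)$. We consider $2k$-periodic sequences $v=(w_j,z_j,y_j)_{j\in\Z}$ in $\R\times\R\times\R^{N-1}$. The norms $\|\cdot\|_\infty$, $\|\cdot\|_1$ and the inner product $\langle\cdot,\cdot\rangle$ are the usual ones, taken over all coordinates in one period. Let $V_k$ be the subspace defined by
$$
w_{1-j}=w_j,\quad z_{-j}=z_j,\quad y_{-j}=-y_j,\qquad \sum_{j=1}^{2k}w_j=\sum_{j=1}^{2k}z_j=0,\quad \sum_{j=1}^{k-1}y_j=0 .
$$
For $v\in V_k$ with $\|v\|_\infty\le1/2$, define charges and positions by
$$
\alpha_j:=(1+w_j)^{m/4},\qquad X_1:=\tfrac12(1+z_0)e,\qquad X_{j+1}-X_j:=(y_j,1+z_j).
$$
Then $X_{1-j}$ and $X_{2k+1-j}$ are the reflections of $X_j$ in the hyperplanes $\{X\cdot e=0\}$ and $\{X\cdot e=k\}$. Moreover $X_k=\big(k-\frac12(1+z_k)\big)e$. With $j':=\min\{j,k+1-j\}$, it follows that
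\begin{equation}\label{cone}
|X_j-(j-\tfrac12)e|\le C\|v\|_\infty\,j',\qquad 1\le j\le k .
\end{equation}
Define
$$
I_k(v):=\frac12\sum_{i=1}^{2k}\sum_{n\ge1}\frac{\alpha_i\alpha_{i+n}}{|X_{i+n}-X_i|^m}.
$$
We denote variations by dots. By periodicity and reflection symmetry,
\begin{equation}\label{dI}
\mathrm dI_k(v)[\dot v]=\sum_{i=1}^k\big(\dot\alpha_i+\alpha_i\dot X_i\cdot\nabla_X\big)\sum_{j\in\Z\setminus\{i\}}\frac{\alpha_j}{|X-X_j|^m}\bigg|_{X=X_i}.
\end{equation}
Our first result says that the equally spaced chain is a saddle point of $I_k$ which is nondegenerate uniformly in $k$.

\begin{theorem}\label{lattice}
There are an inner product $(\cdot,\cdot)_k$ on $V_k$ and a splitting $V_k=V_k^+\oplus V_k^-$, written $v=v^++v^-$, such that, with $C$ independent of $k$,
\begin{itemize}
\item[(i)] $\|v^\pm\|_\infty\le C\|v\|_\infty$ and $\|v\|_\infty\le C\sup\{(v,\dot v)_k:\dot v\in V_k,\ \|\dot v\|_1\le1\}$;
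\item[(ii)] $|\mathrm dI_k(v)[\dot v]-(v^+-v^-,\dot v)_k|\le C\|v\|_\infty^2\|\dot v\|_1$ whenever $\|v\|_\infty\le1/2$.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{Step 1: Taylor expansion.} Put $\kappa=m/4$. The $(i,n)$ term of $I_k$ is $n^{-m}\varphi(w_i,w_{i+n},\bar z,\bar y)$, where $\bar z,\bar y$ are the averages of $z_j,y_j$ over $i\le j<i+n$ and
$$
\varphi(w,w',z,y)=(1+w)^\kappa(1+w')^\kappa\big((1+z)^2+|y|^2\big)^{-m/2}.
$$
The linear part of $\varphi$ is $\kappa(w+w')-mz$, so $\mathrm dI_k(0)=0$ on $V_k$. The quadratic part is
$$
\tfrac{\kappa(\kappa-1)}2(w^2+w'^2)+\kappa^2ww'-m\kappa(w+w')z+\tfrac{m(m+1)}2z^2-\tfrac m2|y|^2 .
$$
Shifts and averages are convolutions with probability measures, and $\zeta(m)=\sum n^{-m}<\infty$. Hence
\begin{equation}\label{taylor}
|\mathrm dI_k(v)[\dot v]-\langle Av,\dot v\rangle|\le C\|v\|_\infty^2\|\dot v\|_1,
\end{equation}
where $A$ is a symmetric convolution operator whose kernel is in $\ell^1(\Z)$ and does not depend on $k$. It has the form $A=A_1\oplus(-A_2)$, with $A_1$ acting on $(w,z)$ and $A_2$ acting on each component of $y$.

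\emph{Step 2: the symbols.} For $|\theta|\le\pi$ put
$$
\mathsf c_n=\cos\frac{n\theta}2,\qquad \mathsf s_n=\frac{\sin(n\theta/2)}{n\sin(\theta/2)},
$$
with $\mathsf s_n=1$ at $\theta=0$. Write $[\mathsf a,\mathsf b]=\sum_{n\ge1}n^{-m}\mathsf a_n\mathsf b_n$ and $[\mathsf a]^2=[\mathsf a,\mathsf a]$. The symbol of $A_2$ is $\frac m2[\mathsf s]^2\ge\frac m2$, since $\mathsf s_1=1$. On the modes $w_j=\hat w\exp(\mathrm ij\theta)$, $z_j=\hat z\exp(\mathrm i(j+\frac12)\theta)$, the operator $A_1$ acts by the matrix
$$
\begin{pmatrix}2\kappa^2[\mathsf c]^2-\kappa\zeta(m)&-m\kappa[\mathsf c,\mathsf s]\\[2pt] -m\kappa[\mathsf c,\mathsf s]&\frac{m(m+1)}2[\mathsf s]^2\end{pmatrix}.
$$
We claim that its determinant $D(\theta)$ is negative for all $\theta$. Since $[\mathsf c]^2\le\zeta(m)$,
\begin{align*}
\frac{D(\theta)}{m\kappa^2[\mathsf s]^2}&=m\Big([\mathsf c]^2-\frac{[\mathsf c,\mathsf s]^2}{[\mathsf s]^2}\Big)+[\mathsf c]^2-\Big(2+\frac2m\Big)\zeta(m)\\
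&\le m[\mathsf c-\mathsf c_1\mathsf s]^2-\Big(1+\frac2m\Big)\zeta(m).
\end{align*}
The number $\mathsf c_n-\mathsf c_1\mathsf s_n$ vanishes if $n=1$ or $\theta=0$. Otherwise it equals $\cos\tau-\lambda\sin\tau$, where $\tau=n|\theta|/2$ and $\lambda=n^{-1}\cot(|\theta|/2)\in[0,1/\tau]$. If $\tau\le\pi/2$, both $\cos\tau$ and $\lambda\sin\tau$ lie in $[0,1]$. If $\tau\ge\pi/2$, the square of their difference is at most $1+4/\pi^2<3/2$. Therefore
$$
m[\mathsf c-\mathsf c_1\mathsf s]^2\le\tfrac32m(\zeta(m)-1).
$$
The right-hand side decreases for $m\ge2$, because each $mn^{-m}$ with $n\ge2$ does. For $2\le m\le3$ it is at most $3(\zeta(2)-1)<2<\frac53\zeta(3)\le(1+\frac2m)\zeta(m)$. For $m\ge3$ it is at most $\frac92(\zeta(3)-1)<1$. This proves the claim.

\emph{Step 3: bounds in $\ell^\infty$.} We use the Wiener--L\'evy theorem \cite[Chapter VI]{Zyg}: if $\psi$ has an absolutely convergent Fourier series and $F$ is analytic near the range of $\psi$, then $F(\psi)$ also has one. At the level of symbols,
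$$
|A_1|=\big(\operatorname{tr}A_1^2-2D\big)^{-1/2}\big(A_1^2-D\,\mathrm{Id}\big),\qquad \det|A_1|=-D>0 .
$$
So $|A_1|^{-1}$, the projections $\frac12(\mathrm{Id}\pm|A_1|^{-1}A_1)$ and $A_2^{-1}$ have kernels in $\ell^1(\Z)$. They are therefore bounded for $\|\cdot\|_\infty$, uniformly in $k$.

The operator $A$ commutes with $(w_j,z_j,y_j)\mapsto(w_{1-j},z_{-j},-y_{-j})$ and preserves sequences of mean zero. Thus $A_1$, and every function of $A_1$, preserves the $(w,z)$ part of $V_k$. Define
$$
(v,\dot v)_k:=\langle|A_1|(w,z),(\dot w,\dot z)\rangle+\langle A_2y,\dot y\rangle .
$$
Let $V_k^+$ be the positive spectral subspace of $A_1$ in $V_k$. Let $V_k^-$ be the sum of the negative one and of the $y$ part of $V_k$. Then (ii) is \eqref{taylor}, and the first bound in (i) holds.

Write $(v,\dot v)_k=\langle Bv,\dot v\rangle$ with $B:V_k\to V_k$. On the $(w,z)$ part, $B^{-1}=|A_1|^{-1}$. Each component of $y$ ranges over the odd sequences orthogonal to $\varsigma_j:=\operatorname{sgn}\sin(\pi j/k)$, and there
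$$
B^{-1}y=A_2^{-1}y-\frac{\langle A_2^{-1}y,\varsigma\rangle}{\langle A_2^{-1}\varsigma,\varsigma\rangle}A_2^{-1}\varsigma .
$$
The numerator is $O(k\|y\|_\infty)$ and the denominator is at least $k/C$. Hence $\|v\|_\infty\le C\|Bv\|_\infty$ on $V_k$. Finally, the orthogonal projection onto $V_k$ symmetrizes, subtracts two means and removes the $\varsigma$ components. It is thus uniformly bounded for $\|\cdot\|_1$, and duality gives the second bound in (i).
\end{proof}

\section{The reduced energy of a chain of bubbles}\label{Red}

\subsection{Statements of the reduction theorems}

From now on we assume the following.
\begin{itemize}
\item[$(\mathcal G)$] There are $L>0$ and a nonempty compact set $\mathcal K\subset\partial\Omega\times\partial\Omega$ such that, for $(a,b)\in\mathcal K$, we have $|a-b|=L$ and the open segment from $a$ to $b$ lies in $\Omega$. For one choice of the sign, the function $\Lambda(a,b):=\pm(|a-b|-L)$ is positive at all points of $(\partial\Omega\times\partial\Omega)\setminus\mathcal K$ close enough to $\mathcal K$.
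\item[$(\mathcal Q)$] $q\in C(\overline\Omega)$ and $2<q\le2_s^*$ on $\overline\Omega$. There is an open set $\mathcal O'\subset\R^N$, containing the closed segments $[a,b]$ for $(a,b)\in\mathcal K$, such that $q=2_s^*$ on $\mathcal O:=\mathcal O'\cap\Omega$.
\end{itemize}
The pairs in $\mathcal K$ are critical points of $|a-b|$, so their chords are orthogonal to $\partial\Omega$ at both ends. No nondegeneracy is required.

\begin{example}\label{ex}\rm
Every convex $\Omega$ satisfies $(\mathcal G)$, with $\mathcal K$ the set of pairs realizing the diameter. Indeed, such a chord is orthogonal to $\partial\Omega$, so by convexity its interior lies in $\Omega$.

Every $\Omega$ with disconnected boundary also satisfies $(\mathcal G)$. Here $\mathcal K$ is the set of pairs realizing the least distance between different components of $\partial\Omega$. By minimality the open segment misses $\partial\Omega$. It cannot lie outside $\Omega$, since by the Jordan--Brouwer theorem each component of $\R^N\setminus\overline\Omega$ has connected boundary.
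\end{example}

Fix a small open neighborhood $\mathcal N$ of $\mathcal K$ in $\partial\Omega\times\partial\Omega$, a small $\rho_0\in(0,1/2)$, and a constant $M>1$ to be chosen in Section~\ref{App}. Let $\mathcal P_k$ be the manifold of all $(a,b,R,\delta,v)$ such that
\begin{gather*}
(a,b)\in\mathcal N,\qquad R\in SO(N),\qquad Re=\frac{b-a}{|b-a|},\\
\frac1{2M}<k^{-m}\omega(\delta)<2M,\qquad v\in V_k,\qquad \|v\|_\infty<\rho_0 .
\end{gather*}
To these parameters we associate the configuration $\xi=(x_j,\delta_j)_{j=1}^k$ given by
$$
\ell:=|a-b|/k,\qquad x_j:=a+\ell RX_j,\qquad \delta_j:=\delta\sqrt{1+w_j}.
$$
This map is a submersion. Indeed, for a nearby configuration, the line through $x_1$ and $x_k$ crosses $\partial\Omega$ transversally near $a$ and $b$, and this gives the new endpoints. We then choose $R$ smoothly, let $\delta^2$ be the mean of the $\delta_j^2$, and read off $v$. This defines a smooth local right inverse through any given point. In particular the set $\mathcal D_k$ of these configurations is open in $(\R^N\times(0,\infty))^k$.

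Put $d(x):=\dist(x,\R^N\setminus\mathcal O)$. Define $X_j^a$ and $X_j^b$ by $x_j^a=a+\ell RX_j^a$ and $x_j^b=a+\ell RX_j^b$, with the reflections of Proposition~\ref{green}. By \eqref{cone}, if $\mathcal N$ and $\rho_0$ are small enough, then for $1\le i,j\le k$,
\begin{equation}\label{geom}
\begin{gathered}
|x_i-x_j|\asymp\ell|i-j|,\qquad d(x_j)\asymp d_\Omega(x_j)\asymp\ell j',\qquad \dist(x_j,\Omega\setminus\mathcal O)\ge1/C,\\
|X_i-X_j^a|\asymp i+j,\qquad |X_i-X_j^b|\asymp2k+2-i-j .
\end{gathered}
\end{equation}
We have $\delta\asymp k^{-m/(m-2)}$ if $m>2$, and $\log(1/\delta)\asymp k^2$ if $m=2$. Hence, for some $\vartheta>0$,
\begin{equation}\label{small}
\e:=\delta/\ell\le Ck^{-\vartheta},\qquad k\delta^{m/2}\le Ck^{-\vartheta}.
\end{equation}
Below, $o(1)$ refers to $k\to\infty$. All estimates are uniform over $\mathcal P_k$ and over the indices of the bubbles. Set
\begin{gather*}
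U_j(x):=\delta_j^{-m/2}U\Big(\frac{x-x_j}{\delta_j}\Big),\qquad S:=\sum_{j=1}^kU_j,\\
B_j:=B\Big(x_j,\frac\ell{\log k}\Big),\qquad \Omega':=\Omega\setminus\bigcup_{j=1}^kB_j .
\end{gather*}

\begin{theorem}\label{reduction}
For large $k$ there are a function $\J\in C^1(\mathcal D_k)$ and positive functions $u_\xi\in C(\overline\Omega)$, $\xi\in\mathcal D_k$, such that $u_\xi$ solves \eqref{eq} whenever $\mathrm d\J(\xi)=0$. Moreover,
\begin{equation}\label{shape}
u_\xi\asymp S,\qquad \int_{B_j}u_\xi^{q(x)}\diff x=\int_{\R^N}U^{2_s^*}\diff x+o(1),\qquad \int_{\Omega'}u_\xi^{q(x)}\diff x=o(k).
\end{equation}
\end{theorem}

To describe $\mathrm d\J$, we introduce the potentials
$$
\Psi_i(X):=\sum_{\substack{1\le j\le k\\ j\ne i}}\frac{\alpha_j}{|X-X_j|^m},\qquad \Psi^a(X):=\sum_{j=1}^k\frac{\alpha_j}{|X-X_j^a|^m},\qquad \Psi^b(X):=\sum_{j=1}^k\frac{\alpha_j}{|X-X_j^b|^m},
$$
and the two energy scales
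$$
\E:=c_0\Big(\int_{\R^N}U^p\Big)^2\e^m,\qquad \mathcal M:=s\mu c_1\,\delta^m\omega(\delta)\iint_{\R^{2N}}\frac{U^p(x)U^p(y)}{|x-y|^{m-2}}\diff x\diff y .
$$
The ratio $\mathcal M/\E$ is a fixed positive multiple of $|a-b|^mk^{-m}\omega(\delta)$, so $\mathcal M\asymp\E$.

\begin{theorem}\label{derivative}
Let $\dot\xi=(\dot x_j,\dot\delta_j)_{j=1}^k$ be any variation. Put $Y_j:=\ell^{-1}R^{-1}\dot x_j$ and
$$
\mathcal V:=\sum_{j=1}^k\frac{|\dot\delta_j|}{\delta_j}+\sum_{j=1}^{k-1}|Y_{j+1}-Y_j|+|Y_k| .
$$
Then
\begin{equation}\label{dJ}
\begin{aligned}
\mathrm d\J(\xi)[\dot\xi]={}&\mathcal M\sum_{i=1}^k(1+w_i)\frac{\dot\delta_i}{\delta_i}\\
&-\E\sum_{i=1}^k\alpha_i\Big(\frac m2\frac{\dot\delta_i}{\delta_i}+Y_i\cdot\nabla\Big)\big(\Psi_i+\Psi^a+\Psi^b\big)(X_i)+o(\E)\,\mathcal V .
\end{aligned}
\end{equation}
\end{theorem}

\subsection{Auxiliary lemmas and proofs of the reduction theorems}

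Write $f(u):=u^{q(x)-1}$ and
$$
W:=\G\Big(\sum_{j=1}^kU_j^p\Big),\qquad \bar g:=S^p+f(S),\qquad h:=\delta^{m/2}\ell^{-m}.
$$

\begin{lemma}\label{size}
The following estimates hold.
\begin{itemize}
\item[(i)] $\G(\bar g\one_{\Omega'})=o(1)\min\{S,h\}$ in $\Omega$.
\item[(ii)] $\int_{\Omega'}\bar gS=o(k\e^m)$. If $\varrho\ge\ell$ is a $1$-Lipschitz function with $\sum_j\ell/\varrho(x_j)\le C\log k$, then $\int_{\Omega'}\bar gS\,\ell/\varrho=o(\e^m)$.
\item[(iii)] $W\asymp S$ in $\Omega$. In $B_j$ we have $h=o(U_j)$, $S=(1+o(1))U_j$ and $W=(1+o(1))U_j$.
\item[(iv)] $\G\bar g\le CS$. For fixed $T\ge1$ and $\Omega_T:=\Omega\setminus\bigcup_jB(x_j,T\delta_j)$, we have $\G(\bar g\one_{\Omega_T})\le(CT^{-2s}+o(1))S$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $r(x):=\min_j|x-x_j|/\ell\le Ck$. If $x_i$ is a point of the chain nearest to $x$, then $|x-x_j|\asymp\ell(r+|i-j|)$. Hence, for $\beta>1$,
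$$
\Sigma_\beta(x):=\sum_{j=1}^k\Big(1+\frac{|x-x_j|}\ell\Big)^{-\beta}\asymp(1+r)^{1-\beta}.
$$
We have $S\ge h\Sigma_m/C$ in $\Omega$ and $S\le Ch(\log k)^m(1+r)^{1-m}$ in $\Omega'$. Also $h^p=\e^{2s}\delta^{m/2}\ell^{-N}$, and $(m-1)p\ge N-1$ because $m\ge2$. In $\Omega\setminus\mathcal O$ we have $S\asymp k\delta^{m/2}\asymp\delta^{m/2}\ell^{-N}(1+r)^{1-N}$. Since $\min q>2$, these facts and \eqref{small} give, after decreasing $\vartheta$,
\begin{equation}\label{master}
\bar g\le Ck^{-\vartheta}\delta^{m/2}\ell^{-N}\Sigma_N,\qquad \bar gS\le Ck^{-\vartheta}\e^m\ell^{-N}\Sigma_{N+1}\qquad\text{in }\Omega'.
\end{equation}
Now (i) follows from the first inequality and the elementary bound
$$
\int_{|Y|\le Ck}|X-Y|^{-m}(1+|Y|)^{-N}\diff Y\le C(1+|X|)^{-m}\log k .
$$
The second inequality in \eqref{master} gives the first part of (ii). For the other part we use $\varrho(x_j)\le\varrho(x)(1+|x-x_j|/\ell)$, which bounds the integral by $Ck^{-\vartheta}\e^m(\log k)^2$.

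Proposition~\ref{green}(i) gives $\G(U_j^p)\asymp U_j$; for the lower bound it suffices to integrate over $B(x_j,\delta_j)$. In $B_j$ we have $\sum_{i\ne j}U_i\le Ch\le C(\log k)^{-m}U_j$. On $B_j\times B_j$ we have $G=(1+o(1))\Phi$, by \eqref{K1} and Proposition~\ref{green}(ii). So, by \eqref{tail}, the integral over $B_j$ contributes $(1+o(1))U_j$ to $W$ in $B_j$. The other balls contribute $O(h)$, and $\Omega'$ contributes $o(h)$. This proves (iii). Finally, (iv) follows from (i), \eqref{tail} and the bound $\bar g\le CU_j^p$ in $B_j$.
\end{proof}

Put $\eta_j^l(x):=\delta_j^{-(N+2s)/2}\eta^l((x-x_j)/\delta_j)$. For $c=(c_j^l)\in\R^{k(N+1)}$ write $c\cdot\eta:=\sum_{j,l}c_j^l\eta_j^l$. We give $C(\overline\Omega)\times\R^{k(N+1)}$ the norm $\|\phi/W\|_\infty+\max|c_j^l|$ and define on it
$$
\mathcal T(\phi,c):=\Big(\phi-\G\big(f'(W)\phi+c\cdot\eta\big),\ \Big(\int\eta_j^l\phi\Big)_{j,l}\Big).
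$$

\begin{lemma}\label{linear}
For large $k$ the operator $\mathcal T$ is invertible and $\|\mathcal T^{-1}\|\le C$.
\end{lemma}

\begin{proof}
Since $\mathcal T$ is a compact perturbation of the identity, it suffices to prove the a priori bound. Suppose that, along a sequence with $k\to\infty$, we have $\|(\phi,c)\|=1$ and $\mathcal T(\phi,c)\to0$. Note that $|f'(W)\phi+c\cdot\eta|\le C\bar g$.

Choose any indices $j=j(k)$ and set $\tilde\phi(y):=\delta_j^{m/2}\phi(x_j+\delta_jy)$. Along a subsequence, $c_j^l\to c^l$, and $\tilde\phi$ converges weakly-$*$ on bounded sets to some $\phi_\infty$ with $|\phi_\infty|\le U$. By Lemma~\ref{size}(iii) and (iv), the source outside $B(x_j,T\delta_j)$ contributes at most $(CT^{-2s}+o(1))U_j$ to $\phi$ in $B_j$. Convolution with $\Phi$ is compact from $L^\infty(B(0,T))$ to $C_{\rm loc}(\R^N)$. Letting $k\to\infty$ and then $T\to\infty$, we see that $\tilde\phi\to\phi_\infty$ locally uniformly and
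$$
\phi_\infty=\Phi*\Big(pU^{p-1}\phi_\infty+\sum_lc^l\eta^l\Big),\qquad \int\eta^l\phi_\infty=0\quad(0\le l\le N).
$$
Multiplying the equation by $pU^{p-1}Z^l$ and integrating gives $c^l=0$. Then Proposition~\ref{nondeg} gives $\phi_\infty=0$.

Since $j(k)$ was arbitrary, $\max|c_j^l|\to0$, and $\phi/W\to0$ uniformly on $\Omega\setminus\Omega_T$ for every $T$. Lemma~\ref{size}(iv) now yields $\|\phi/W\|_\infty\le CT^{-2s}+o(1)$. For large $T$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{reduction}]
For positive $u\in C(\overline\Omega)$ consider
$$
\mathcal F(u,c):=\Big(u-\G\big(f(u)+c\cdot\eta\big),\ \Big(\int\eta_j^l(u-U_j)\Big)_{j,l}\Big).
$$
The function $f(W)-\sum_iU_i^p$ is $o(\bar g)$ in each $B_j$ and $O(\bar g)$ in $\Omega'$. So $\mathcal F(W,0)=o(1)$ by Lemma~\ref{size}. If $\|u/W-1\|_\infty\le1/2$, then $|f'(u)-f'(W)|W\le C\|u/W-1\|_\infty\,\bar g$, and therefore
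$$
\|D\mathcal F(u,c)-\mathcal T\|\le C\|u/W-1\|_\infty .
$$
By Lemma~\ref{linear} and the contraction principle, $\mathcal F$ has a unique zero $(u,c)=(u_\xi,c_\xi)$ in a ball of fixed small radius about $(W,0)$. Its distance from $(W,0)$ is $o(1)$, and it is $C^1$ in $\xi$ by the implicit function theorem. With $g:=f(u)+c\cdot\eta$ we have
\begin{equation}\label{g}
u=\G g=(1+o(1))W,\qquad |g|\le C\bar g,\qquad g=(1+o(1))U_j^p\ \text{ in }B_j .
\end{equation}
Together with Lemma~\ref{size}, this gives \eqref{shape}.

Define
$$
\J(\xi):=\frac12\int_\Omega gu\diff x-\int_\Omega\frac{u^{q(x)}}{q(x)}\diff x .
$$
The operator $\G$ is symmetric, and $\int\eta_j^lu=\int\eta^lU$ does not depend on $\xi$. Hence
\begin{equation}\label{dJ0}
\mathrm d\J[\dot\xi]=\int(c\cdot\eta)\,\dot u=-\sum_{j,l}c_j^l\int\dot\eta_j^l\,u .
\end{equation}
Fix $j$ and take the $N+1$ variations $\delta_j\partial_{\delta_j}$, $\delta_j\nabla_{x_j}$. For them,
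$$
\int\dot\eta_j^lu=\int\dot\eta_j^lU_j+o(1)=-\int\eta_j^l\dot U_j+o(1),
$$
and the last integrals, with their sign, form the identity matrix $\big(\int\eta^lZ^{l'}\big)$. So $\mathrm d\J(\xi)=0$ forces $c=0$, which means that $u_\xi$ solves \eqref{eq}.
\end{proof}

The next lemma is an identity of Pohozaev type.

\begin{lemma}\label{poho}
Let $\Theta\in C_c^\infty(\mathcal O;\R^N)$ satisfy $\Theta(x)=\dot x_j+(\dot\delta_j/\delta_j)(x-x_j)$ in $B_j$ for every $j$. Then
$$
\mathrm d\J[\dot\xi]=-\frac12\iint_{\Omega\times\Omega}G_\Theta(x,y)\,g(x)g(y)\diff x\diff y,
$$
where
$$
G_\Theta:=G_\Theta^0+\frac{\Div\Theta(x)+\Div\Theta(y)}{p+1}\,G,\qquad G_\Theta^0:=\Theta(x)\cdot\nabla_xG+\Theta(y)\cdot\nabla_yG .
$$
\end{lemma}

\begin{proof}
We first note that $u,g\in C^1(\mathcal O)$. Indeed, $\int H(\cdot,y)g(y)\diff y$ is $C^1$ in $\Omega$. Convolution with $K$ locally raises H\"older--Zygmund regularity by $2s$, and $g=u^p+c\cdot\eta$ with $u>0$ in $\mathcal O$. Finitely many iterations give the assertion.

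Let $D_\Theta\psi:=\Theta\cdot\nabla\psi+\frac p{p+1}(\Div\Theta)\psi$. Since $\frac{Np}{p+1}=\frac{N+2s}2$, we have $\dot\eta_j^l=-D_\Theta\eta_j^l$. Moreover, $uD_\Theta(u^p)=\frac p{p+1}\Div(u^{p+1}\Theta)$ has integral zero. So \eqref{dJ0} becomes
$$
\mathrm d\J[\dot\xi]=\int uD_\Theta g=\frac12\iint G(x,y)\big[g(y)D_\Theta g(x)+g(x)D_\Theta g(y)\big]\diff x\diff y .
$$
We integrate by parts in $(x,y)$ on $\{|x-y|>t\}$. The boundary term contains the factor $\Theta(x)-\Theta(y)$, so it is $O(t^{N-m})$ and vanishes as $t\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{derivative}]
We have $Y_i=Y_k-\sum_{n=i}^{k-1}(Y_{n+1}-Y_n)$. By linearity it is enough to prove \eqref{dJ}, with error $o(\E)$, in the two cases below. Fix $c_*\in(0,1/8)$ such that $d(x_j)\ge4c_*\ell$ for all $j$. We shall use the decomposition
\begin{equation}\label{split}
G_\Theta^0=(\Theta(x)-\Theta(y))\cdot\nabla K(x-y)+\Theta(x)\cdot\nabla_xH+\Theta(y)\cdot\nabla_yH
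\end{equation}
and the following consequence of \eqref{g}:
\begin{equation}\label{charge}
g>0\ \text{ in }B_j,\qquad \int_{B_j}g=(1+o(1))\,\alpha_j\delta^{m/2}\int_{\R^N}U^p .
\end{equation}

\noindent{\bf Case 1:} $Y_i=E$ for $i\le n$, where $|E|=1$ and $1\le n\le k$, and all other components of $\dot\xi$ vanish.

Take $\Theta=\ell\chi_0\chi_1RE$ with smooth cutoff functions whose gradients are $O(1/\ell)$. Here $\chi_0=0$ where $d\le c_*\ell$ and $\chi_0=1$ where $d\ge2c_*\ell$. Further, $\chi_1=1$ where $(x-x_n)\cdot Re\le\ell/8$ and $\chi_1=0$ where $(x-x_n)\cdot Re\ge\ell/4$. Put
$$
\varrho(x):=\ell+\min\{d(x),\,|(x-x_n)\cdot Re|\}.
$$
This function is admissible in Lemma~\ref{size}(ii), and $\nabla\Theta$ is supported in $\Omega'\cap\{\varrho\le2\ell\}$. We claim that
\begin{equation}\label{kernel}
|G_\Theta^0(x,y)|\le C\frac\ell{\varrho(x)}|x-y|^{-m}.
\end{equation}
If $|x-y|\ge\varrho(x)/4$, this follows from Proposition~\ref{green}(i). Otherwise we use \eqref{split}. Its first term is $O(|x-y|^{-m})$ and vanishes unless $\varrho(x)\le4\ell$. The other two terms are $O(\ell\varrho(x)^{-m-1})$ by Proposition~\ref{green}(ii), because $\varrho(y)\asymp\varrho(x)$ and $d_\Omega\ge\varrho/C$ on the support of $\Theta$. This proves \eqref{kernel}.

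By \eqref{kernel}, symmetry and Lemma~\ref{size}(iv), the integral of $G_\Theta^0\,g(x)g(y)$ over the set where $x\in\Omega'$ or $y\in\Omega'$ is bounded in absolute value by
$$
C\int_{\Omega'}\bar gS\,\frac\ell\varrho=o(\E).
$$
The terms containing $\Div\Theta$ obey the same bound. Lemma~\ref{poho} and \eqref{split} thus give
\begin{align*}
\mathrm d\J[\dot\xi]=-\ell RE\cdot\sum_{i\le n}\bigg[&\sum_{j>n}\iint_{B_i\times B_j}\nabla K(x-y)\,g(x)g(y)\\
&+\sum_{j=1}^k\iint_{B_i\times B_j}\nabla_xH(x,y)\,g(x)g(y)\bigg]+o(\E).
\end{align*}
We compare this with \eqref{dJ}. There the terms of $\Psi_i$ with $i,j\le n$ cancel in pairs. In both formulas the remaining direct terms are $O(\E|i-j|^{-m-1})$, with $i\le n<j$. The terms coming from $H$, $\Psi^a$ and $\Psi^b$ are $O(\E(i'+|i-j|)^{-m-1})$. Hence the direct terms with $|i-j|>T$, and the other terms with $i'+|i-j|>T$, add up to $O(\E T^{1-m})$, uniformly in $n$ and $k$.

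For fixed $T$ a bounded number of terms remains. They agree up to $o(\E)$, by \eqref{K1}, Proposition~\ref{green}(iii), \eqref{charge} and the fact that the balls $B_j$ have radius $o(\ell)$. Letting $k\to\infty$ and then $T\to\infty$ settles this case.

\noindent{\bf Case 2:} $\dot\delta_i=\delta_i$ for one index $i$, and all other components of $\dot\xi$ vanish.

Take $\Theta=\chi(x)(x-x_i)$, where $\chi=1$ on $B(x_i,c_*\ell)$, $\chi$ is supported in $B^*:=B(x_i,2c_*\ell)$ and $|\nabla\chi|\le C/\ell$. By \eqref{split},
$$
|G_\Theta|\le C\big(\one_{B^*}(x)+\one_{B^*}(y)\big)|x-y|^{-m}.
$$
So the set where $x\in\Omega'$ or $y\in\Omega'$ contributes at most
$$
C\int_{B^*\cap\Omega'}\bar gS+C\int_{B^*}\bar g\,\G(\bar g\one_{\Omega'})=o(\E).
$$
Here we used Lemma~\ref{size}(ii) with $\varrho=\ell+|x-x_i|$, Lemma~\ref{size}(i), and the bound $\int_{B^*}\bar g\le C\delta^{m/2}$.

Since $\frac N{p+1}=\frac m2$, Proposition~\ref{green} and \eqref{K2} give
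\begin{align*}
G_\Theta&=\big(\tfrac m2+o(1)\big)G(x_i,x_j)&&\text{on }B_i\times B_j,\ j\ne i,\\
G_\Theta&=-2s\mu K_{s+1}(x-y)+mH(x_i,x_i)+o(\ell^{-m})&&\text{on }B_i\times B_i .
\end{align*}
By \eqref{K2}, $K_{s+1}(\delta_iy)/\omega(\delta_i)\to c_1|y|^{2-m}$. This quotient is at most $C|y|^{2-m}$ if $m>2$, and at most $C(1+|\log|y||)$ if $m=2$. Also $\delta_i^m\omega(\delta_i)=(1+w_i+o(1))\delta^m\omega(\delta)$. So \eqref{g} and dominated convergence yield
$$
s\mu\iint_{B_i\times B_i}K_{s+1}(x-y)\,g(x)g(y)=\mathcal M\,(1+w_i+o(1)).
$$
By \eqref{charge}, the remaining terms of $\mathrm d\J[\dot\xi]$ equal
$$
-\frac m2\,\E\,\alpha_i\,\frac{\ell^m}{c_0}\bigg[\sum_{j\ne i}\alpha_jK(x_i-x_j)+\sum_{j=1}^k\alpha_jH(x_i,x_j)\bigg]+o(\E).
$$
We truncate these sums as in Case 1; the tails are again $O(\E T^{1-m})$. The expression becomes $-\frac m2\E\alpha_i(\Psi_i+\Psi^a+\Psi^b)(X_i)+o(\E)$, as required.
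\end{proof}

\section{Application}\label{App}

\subsection{The existence of solutions}

We can now state the main result.

\begin{theorem}\label{main}
Let $(\mathcal S)$, $(\mathcal G)$ and $(\mathcal Q)$ hold. Then, for every sufficiently large integer $k$, problem \eqref{eq} has a solution $u_k$ such that
$$
\lim_{k\to\infty}\frac1k\int_\Omega u_k^{q(x)}\diff x=\int_{\R^N}U^{2_s^*}\diff x .
$$
In particular, \eqref{eq} has infinitely many solutions. Moreover, every subsequence has a further subsequence along which, for some $(a,b)\in\mathcal K$,
$$
\frac1k\,u_k^{q(x)}\diff x\ \overset{*}{\rightharpoonup}\ \Big(\frac1L\int_{\R^N}U^{2_s^*}\Big)\,\mathcal H^1|_{[a,b]}
$$
as measures on $\overline\Omega$, and $u_k\to0$ uniformly on compact subsets of $\overline\Omega\setminus[a,b]$.
\end{theorem}

Taking $s=1$ and $q\equiv\frac{2N}{N-2}$, and recalling Example~\ref{ex}, we obtain the following.

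\begin{corollary}\label{cor}
Let $N\ge4$, and let $\Omega\subset\R^N$ be a smooth bounded domain which is convex or has disconnected boundary. Then, for every $\mu>0$, problem \eqref{LN} has a sequence of solutions whose energies tend to infinity. In particular, the Lin--Ni conjecture is false in $\Omega$.
\end{corollary}

Thus, for $N\ge7$, there is no convex domain in which the energy bound in \cite{DRW} can be removed.

\subsection{Proof of Theorem~\ref{main}}

We regard $\J$ as a function on $\mathcal P_k$. Since $\mathcal P_k\to\mathcal D_k$ is a submersion, each of its critical points gives a solution. For $(a,b)\in\mathcal N$, let $\sigma(a,b)$ be the larger of the angles between the chord and the normal lines to $\partial\Omega$ at $a$ and at $b$. The next lemma describes the three groups of partial derivatives of $\J$.

\begin{lemma}\label{partial}
The following hold, with constants independent of $k$ and $M$.
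\begin{itemize}
\item[(i)] $|\mathrm d_v\J[\dot v]+\E\,\mathrm dI_k(v)[\dot v]|\le\E\,(C\sigma(a,b)+o(1))\|\dot v\|_1$.
\item[(ii)] $\delta\,\partial_\delta\J=k\E\,(\mathcal M/\E-\gamma_1+o(1))$, where $\gamma_1\asymp1$.
\item[(iii)] For a variation of $(a,b,R)$ of unit size, with $\delta$ and $v$ fixed,
$$\mathrm d\J=k\E\big(\gamma_2\,\mathrm d\log|a-b|+o(1)\big),\quad\text{where }\gamma_2\asymp1 .$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) Here $Y_i=\dot X_i$ and $\max|Y_i|\le\mathcal V\le C\|\dot v\|_1$. Also $\frac m2\alpha_i\dot\delta_i/\delta_i=\dot\alpha_i$. The first sum in \eqref{dJ} equals $\frac12\sum_{i=1}^k\dot w_i=0$. It remains to compare the second sum with \eqref{dI}.

We have $|X_j^a-X_{1-j}|\le C\sigma j$. So replacing $X_j^a$ by $X_{1-j}$ changes $\Psi^a(X_i)$ by $O(\sigma i^{1-m})$ and $\nabla\Psi^a(X_i)$ by $O(\sigma i^{-m})$. The same holds at the other end, with $X_{2k+1-j}$ in place of $X_{1-j}$ and $k+1-i$ in place of $i$. The charges with $j\le-k$ or $j>2k$ in \eqref{dI} produce at $X_i$ a potential $O(k^{1-m})$ with gradient $O(k^{-m})$. Summing over $i$ gives (i).

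(ii) Apply \eqref{dJ} with $\dot\delta_i=\delta_i$ and $Y_i=0$ for all $i$. We get (ii) with
$$
\gamma_1=\frac m{2k}\sum_{i=1}^k\alpha_i(\Psi_i+\Psi^a+\Psi^b)(X_i),
$$
and $\gamma_1\asymp1$ by \eqref{geom}.

(iii) Let $Q:=(\dot\ell/\ell)\mathrm{Id}+R^{-1}\dot R$. Then
$$
Y_i=\ell^{-1}R^{-1}\dot a+QX_i=\ell^{-1}R^{-1}\dot b+Q(X_i-ke),
$$
so $\mathcal V\le Ck$. Since $R^{-1}\dot R$ is antisymmetric,
$$
-\sum_{i=1}^k\alpha_iY_i\cdot\nabla\Psi_i(X_i)=k\gamma_2\frac{\dot\ell}\ell,\qquad \gamma_2:=\frac mk\sum_{1\le i<j\le k}\frac{\alpha_i\alpha_j}{|X_i-X_j|^m}\asymp1 .
$$
The vector $\dot a$ is parallel to the tangent hyperplane at $a$. Hence its contributions to $\sum_i\alpha_iY_i\cdot\nabla\Psi^a(X_i)$ from the pairs $(i,j)$ and $(j,i)$ cancel. What is left of this sum is at most $C\sum_{i,j\le k}i\,(i+j)^{-m-1}\le C\log k$. The second expression for $Y_i$ gives the same bound for $\Psi^b$.
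\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We choose $M$, then $\rho$, then $t$, and finally $k$.

Recall that $\mathcal M/\E$ is a fixed multiple of $|a-b|^mk^{-m}\omega(\delta)$. By Lemma~\ref{partial}(ii) we can fix $M$ so large that, for large $k$,
$$
\partial_\delta\J>0\ \text{ if }k^{-m}\omega(\delta)=M,\qquad \partial_\delta\J<0\ \text{ if }k^{-m}\omega(\delta)=M^{-1}.
$$
Since $\omega$ is decreasing, $\partial_\delta\J$ points into the interval $\mathcal I_k:=\{\delta:M^{-1}\le k^{-m}\omega(\delta)\le M\}$ at both endpoints.

Let $\nabla_v$ be the gradient with respect to $(\cdot,\cdot)_k$. Theorem~\ref{lattice} and Lemma~\ref{partial}(i) give
\begin{equation}\label{gradv}
\E^{-1}\nabla_v\J=-v^++v^-+\mathsf r,\qquad \|\mathsf r^\pm\|_\infty\le C_*\big(\|v\|_\infty^2+\sigma(a,b)\big)+o(1).
\end{equation}
Fix $\rho\in(0,\rho_0/2)$ with $16C_*\rho\le1$, and consider the polytopes $\mathcal B^\pm:=\{v\in V_k^\pm:\|v\|_\infty\le\rho\}$.

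By $(\mathcal G)$, the sets $\mathcal N_t:=\{(a,b)\in\mathcal N:\Lambda(a,b)\le t\}$ are compact for small $t>0$ and shrink to $\mathcal K$ as $t\to0$. On $\mathcal K$ we have $\sigma=0$. By Sard's theorem we can therefore fix a small regular value $t\in(0,\rho)$ of $\Lambda$ such that $C_*\sigma\le\rho/4$ on $\mathcal N_t$. Then
$$
\Xi:=\Big\{(a,b,R):(a,b)\in\mathcal N_t,\ R\in SO(N),\ Re=\frac{b-a}{|b-a|}\Big\}
$$
is a compact manifold with boundary $\{\Lambda=t\}$, and it does not depend on $k$.

Consider the gradient of $\J$ on $\Xi\times\mathcal I_k\times\mathcal B^+\times\mathcal B^-$. We use the product of a fixed metric in $(a,b,R)$, the usual metric in $\delta$ and the metric $(\cdot,\cdot)_k$ in $v$. For large $k$ we have $\|\mathsf r^\pm\|_\infty\le3\rho/4$ on this set. So, by \eqref{gradv}, the gradient points strictly inward on every face of $\mathcal B^+$ and strictly outward on every face of $\mathcal B^-$. It points strictly inward at the ends of $\mathcal I_k$. Finally, apply Lemma~\ref{partial}(iii) in the direction $\nabla\Lambda$, which does not vanish on $\partial\Xi$. For large $k$, the gradient points strictly outward on all of $\partial\Xi$ if the sign in $(\mathcal G)$ is plus, and strictly inward on all of $\partial\Xi$ if it is minus.

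Proposition~\ref{block} now gives a critical point of $\J$ for every $k\ge k(\rho)$. By Theorem~\ref{reduction} it yields a solution satisfying \eqref{shape}.

Since $\rho$ can be taken arbitrarily small, we can choose these solutions $u_k$ with $\rho=\rho_k\to0$ slowly. Their endpoints $(a_k,b_k)$ then approach $\mathcal K$, and \eqref{cone} shows that
$$
\max_{1\le j\le k}\Big|x_j-a_k-\frac jk(b_k-a_k)\Big|\to0 .
$$
The assertions about the integrals and the limit measure follow from \eqref{shape}. Away from the limiting chord we have $u_k\le Ck\delta^{m/2}\to0$, by \eqref{shape} and \eqref{small}.
\end{proof}

\appendix
\section{An auxiliary result}

The following is a standard form of the Wa\.zewski--Conley principle \cite{Con}. We include the short proof. By a \emph{block} we mean a finite product of nonempty factors, each of which is a compact smooth manifold with possibly empty boundary or a compact convex polytope. We regard it as a subset of a manifold without boundary of the same dimension. Its \emph{faces} are obtained by restricting one factor to its boundary or, for a polytope, to a facet.

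\begin{proposition}\label{block}
Let $D_+$ and $D_-$ be blocks, and let $F$ be a $C^1$ function near $D:=D_+\times D_-$. Suppose that, for some Riemannian metric, $\nabla F$ points strictly outward on every face of $D$ coming from $D_+$ and strictly inward on every face coming from $D_-$. Then $F$ has a critical point in $D$.
\end{proposition}

\begin{proof}
Suppose not. Approximating $\nabla F$, we find a smooth vector field $Z$ with the same behavior on the faces and with $\mathrm dF[Z]\ge c>0$ on $D$. Every trajectory of $-Z$ leaves $D$ within a bounded time. It cannot leave before it reaches $D_+\times\partial D_-$, and it leaves immediately on reaching this set. So the first hitting time is continuous, and the flow gives a strong deformation retraction of $D$ onto $D_+\times\partial D_-$. By the K\"unneth formula with coefficients in $\Z_2$,
$$
0=H_*(D,D_+\times\partial D_-)=H_*(D_+)\otimes H_*(D_-,\partial D_-).
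$$
But $H_0(D_+)\ne0$, and the compact topological manifold $D_-$ has a nonzero fundamental class in $H_*(D_-,\partial D_-)$. This is a contradiction.
\end{proof}

\end{document}
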